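\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\de}{\mathrm{d}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Span}{Span}

\begin{document}
\title{Beyond the even part of the Chowla--Milnor space}
\author{Claude}
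\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix an integer $k\geqslant2$, and let $V_k(q)$ be the $\Q$-span of the Hurwitz zeta values $\zeta(k,a/q)$ with $1\leqslant a<q$ and $\gcd(a,q)=1$. The Chowla--Milnor conjecture states that $\dim V_k(q)=\varphi(q)$. The even parts of these values are algebraic multiples of $\pi^k$ and account for $\varphi(q)/2$ dimensions. We prove that $\dim V_k(q)\geqslant\varphi(q)/2+\psi(q)q^{2/3}$ for almost all $q$, where $\psi$ is any function tending to zero. So this many odd parts are linearly independent even modulo the even parts. We also prove that $\dim V_k(q)=\varphi(q)/2$ for at most $O(\log^7X)$ moduli $q\leqslant X$, and we obtain power lower bounds over number fields of degree up to $q$. The proof uses a single interpolation determinant at roots of unity of many different orders.
\end{abstract}

\section{Introduction}

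For an integer $k\geqslant2$ and a real number $x\in(0,1]$, consider the Hurwitz zeta value
\[
\zeta(k,x):=\sum_{j=0}^{+\infty}\frac1{(j+x)^k}.
\]
The following conjecture is due to Chowla and Chowla \cite{CC} for $k=2$ and prime $q$, and to Milnor \cite{Mil} in general; see \cite{GMR}.

\begin{conjecture}[The Chowla--Milnor conjecture]\label{conj}
For all integers $k\geqslant2$ and $q\geqslant3$, the numbers $\zeta(k,a/q)$ with $1\leqslant a<q$ and $\gcd(a,q)=1$ are linearly independent over $\Q$.
\end{conjecture}

The cases $(k,q)=(2,3)$ and $(2,6)$ follow from the work of Calegari, Dimitrov and Tang \cite{CDT}. To describe what is known for large $q$, we use the spaces of \cite{GMR,LL}.

\begin{definition}
Put $\zeta^{\pm}(k,x):=\zeta(k,x)\pm(-1)^k\zeta(k,1-x)$. As $a$ runs over the integers in $[1,q)$ coprime to $q$, the numbers $\zeta(k,a/q)$ span a $\Q$-vector space $V_k(q)$. The numbers $\zeta^{+}(k,a/q)$ span its \emph{even part} $V_k^+(q)$, and the numbers $\zeta^{-}(k,a/q)$ span its \emph{odd part} $V_k^-(q)$.
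\end{definition}

Write $K_q:=\Q(e^{2\pi i/q})$. We have $V_k(q)=V_k^+(q)+V_k^-(q)$, and by \cite[\S1]{GMR},
\begin{equation}\label{even}
V_k^+(q)\subset(2\pi i)^kK_q,\qquad \dim_\Q V_k^+(q)=\frac{\varphi(q)}2.
\end{equation}
Hence Conjecture \ref{conj} says that the \emph{excess}
\[
\ex_k(q):=\dim_\Q V_k(q)-\frac{\varphi(q)}2=\dim_\Q V_k^-(q)-\dim_\Q\big(V_k^+(q)\cap V_k^-(q)\big)
\]
equals $\varphi(q)/2$. This has two halves: the odd part should be large, and it should meet the even part trivially. For the first half, the following bounds are known.

\begin{theorem}[Lai--Li \cite{LL}, Li \cite{Li}]\label{known}
Fix $k\geqslant2$. As $q\to+\infty$, one has, respectively,
\[
\dim_\Q V_k^-(q)\geqslant\Big(\frac1{\log2}-o(1)\Big)\log q
\qquad\text{and}\qquad
\dim_\Q V_k^-(q)\gg_k\sqrt{\frac q{\log q}}.
\]
\end{theorem}

These bounds do not rule out $V_k^-(q)\subset V_k^+(q)$, so they say nothing about the excess. Gun, Murty and Rath \cite{GMR} showed that if $k$ is odd and $q,q'\geqslant3$ are coprime, then $\ex_k(q)\geqslant1$ or $\ex_k(q')\geqslant1$. See \cite{Cha} for another proof, and \cite{CGR} for the problem over number fields. An appendix to \cite{Li} deduces the whole of Conjecture \ref{conj} from an external input, described there as the Dirichlet $L$-value theorem of arithmetic tensor geometry. We have not examined that input. Like the main theorems of \cite{Li}, the results below are independent of it.

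For almost all $q$, our main result strengthens Theorem \ref{known} in two ways: it bounds the excess itself, and it has exponent $2/3$. Here `almost all' refers to natural density, or to relative density in the case of primes.

\begin{theorem}\label{main}
Fix an integer $k\geqslant2$ and a positive function $\psi$ with $\psi(q)\to0$ as $q\to+\infty$.
\begin{enumerate}
\item[\textup{(1)}] For almost all integers $q$,
\[
\dim_\Q V_k(q)\geqslant\frac{\varphi(q)}2+\psi(q)\,q^{2/3}.
\]
In particular, $\dim_\Q V_k^-(q)\geqslant\psi(q)q^{2/3}$ for almost all $q$.
\item[\textup{(2)}] For almost all primes $p$, we have $\ex_k(p)\geqslant\psi(p)\,p^{2/3}(\log p)^{-1/3}$.
\item[\textup{(3)}] For almost all integers $q$, we have $\dim_{K_q}\Span_{K_q}V_k(q)\geqslant\psi(q)\,q^{1/3}(\log q)^{-2/3}$.
\end{enumerate}
\end{theorem}

All three parts come from one estimate for the exceptional moduli. For real $d,d'\geqslant0$, say that a subset of $\C$ has \emph{type $(d,d')$ at $q$} if it lies in $W+W'$, where $W\subset\C$ is a $\Q$-vector space of dimension at most $d$ and $W'\subset\C$ is a $K_q$-vector space of dimension at most $d'$. By \eqref{even}, the space $V_k(q)$ has type $(\ex_k(q),1)$ at $q$.

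\begin{theorem}\label{quant}
Let $k\geqslant2$, $X\geqslant2$ and $d,d'\geqslant1$. Let $\cQ$ be the set of integers $q\in(X,2X]$ such that $V_k(q)$ has type $(d,d')$ at $q$. Then
\begin{equation}\label{quant1}
\sum_{q\in\cQ}\varphi(q)\ll_k\big(d+\sqrt{d'X}\big)^3\log X.
\end{equation}
If $d^2\geqslant d'X^{1+\varepsilon}$ with $\varepsilon>0$, then
\begin{equation}\label{quant2}
\sum_{q\in\cQ}\varphi(q)\ll_{k,\varepsilon}d^3.
\end{equation}
\end{theorem}

For smaller lower bounds the exceptional set becomes very thin, and the field of coefficients may vary freely. Let $\delta_k(q)$ be the least value of $\dim_F\Span_FV_k(q)$ over all number fields $F\subset\C$ with $[F:\Q]\leqslant q$. The choice $F=K_q$ shows that $\ex_k(q)\geqslant\delta_k(q)-1$.

\begin{theorem}\label{thin}
Fix integers $k\geqslant2$, $D\geqslant3$ and $s\geqslant1$. As $X\to+\infty$,
\begin{align*}
\#\{3\leqslant q\leqslant X:\ \delta_k(q)\leqslant q^{1/D^2}\}&\ll X^{6/D},\\
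\#\{3\leqslant q\leqslant X:\ \delta_k(q)\leqslant s\}&\ll(\log X)^{s+6}.
\end{align*}
In particular, $\dim_\Q V_k(q)>\varphi(q)/2$ for all but $O(\log^7X)$ integers $q\leqslant X$.
\end{theorem}

We do not reach an excess of order $\varphi(q)$. Also, unlike Theorem \ref{known}, our results allow an infinite set of exceptional moduli.

The proofs of Theorem \ref{known} construct small linear forms for one modulus. We treat all exceptional moduli together. We expand the polylogarithms $\Li_k(z),\Li_k(z^2),\dots,\Li_k(z^m)$ at every root of unity of exceptional order, and form one determinant from the Taylor coefficients. Rational relations between Hurwitz zeta values give relations between polylogarithms that respect Galois conjugation. Relations modulo the even part need not respect it. We therefore use those relations only at the few roots of unity on certain short arcs. Their cost is then added to the rational dimension instead of multiplying it (Lemma \ref{cover}).

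The tools have a long history. Interpolation determinants are due to Laurent \cite{Lau}. Our zero estimate is a form of Shidlovsky's lemma at several points, as in \cite{BB,Fis1}. Passing to a subobject of extremal slope is familiar from \cite{FW}. Fischler \cite{Fis2} showed, for odd zeta values, that a non-explicit construction can replace a logarithmic bound by a power. Relations between values of $G$-functions at several points are also studied in \cite{BBU}.

The paper is organized as follows. In \S\ref{S2} we collect three elementary lemmas. In \S\ref{S3} we construct the linear forms, and in \S\ref{S4} we connect them with $V_k(q)$. The zero estimate is proved in \S\ref{S5}, and the determinant is estimated in \S\ref{S6}. We choose the arcs in \S\ref{S7} and deduce the theorems in \S\ref{S8}.

\textbf{Notation}: The integer $k\geqslant2$ is fixed throughout. We write $\Li_j(z)=\sum_{a\geqslant1}z^a/a^j$ and $L_n=\operatorname{lcm}\{1,\dots,n\}$. Logarithms are principal. The coefficient of $w^p$ in a power series $f$ is denoted by $[w^p]f$.

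\section{Preliminaries}\label{S2}

\begin{lemma}\label{fourier}
For every $q\geqslant3$ there is a polynomial $F_q(z)$ with coefficients in $V_k(q)$ such that $\Li_k(\omega)=F_q(\omega)$ whenever $\omega^q=1$.
\end{lemma}

\begin{proof}
Splitting the series into residue classes shows that $F_q(z)=q^{-k}\sum_{a=1}^q\zeta(k,a/q)z^a$ has the required values. By \cite[Corollary 4.2 (2)]{LL}, we have $\zeta(k,a/q)\in V_k(q)$ for all $1\leqslant a<q$, coprime to $q$ or not. The case $a=q$ follows from $(q^k-1)\zeta(k,1)=\sum_{a=1}^{q-1}\zeta(k,a/q)$.
\end{proof}

\begin{lemma}\label{fractions}
Let $X$ be sufficiently large, let $X<q\leqslant2X$, and let $I$ be a closed interval of length $|I|\geqslant X^{-9/10}/8$. Then the number of fractions $a/q\in I$ with $\gcd(a,q)=1$ lies between $|I|\varphi(q)/2$ and $2|I|\varphi(q)$.
\end{lemma}

\begin{proof}
By M\"obius inversion, this number differs from $|I|\varphi(q)$ by at most the number of divisors of $q$. The latter is $X^{o(1)}$, whereas $|I|\varphi(q)\geqslant X^{1/10-o(1)}$.
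\end{proof}

The next lemma is the usual upper bound for an interpolation determinant, stated for several groups of rows.

\begin{lemma}\label{det}
Let $B$ be a complex square matrix of order $M$. Let $\kappa$ be a positive integer and let $H,G_1,\dots,G_J>0$. Let $I_1,\dots,I_J$ be disjoint sets of rows, with $T_j=|I_j|$. Assume that the entries of all other rows have modulus at most $H$. Assume also that for each $j$ there are vectors $\mathbf a_{j,c,l}$ \textup{(}$0\leqslant c<\kappa$, $l\geqslant0$\textup{)}, with entries of modulus at most $G_j$, such that each row in $I_j$ can be written as
\[
\sum_{c=0}^{\kappa-1}\sum_{l=0}^{+\infty}\gamma_{c,l}\,\mathbf a_{j,c,l}\qquad\text{with}\quad|\gamma_{c,l}|\leqslant2^{-l}H.
\]
Then
\[
|\det B|\leqslant(10\kappa MH)^M\prod_{j=1}^JG_j^{T_j}\exp\Big(-\frac{T_j^2}{4\kappa}\Big).
\]
\end{lemma}

\begin{proof}
Expand the determinant by multilinearity. A term assigns a pair $(c,l)$ to each row of each $I_j$. Its modulus is at most $M!\,H^M2^{-\sum l}\prod_jG_j^{T_j}$. The term vanishes unless the pairs assigned within each $I_j$ are distinct. For $T$ distinct pairs we have
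\[
\sum l\geqslant\sum_{a=0}^{T-1}\Big\lfloor\frac a\kappa\Big\rfloor\geqslant\frac{T^2}{2\kappa}-T.
\]
Write $2^{-l}=e^{-l/2}(\sqrt e/2)^l$. Then the sum of $2^{-\sum l}$ over all sequences of $T$ distinct pairs is at most
\[
\exp\Big(-\frac{T^2}{4\kappa}+\frac T2\Big)\Big(\frac{\kappa}{1-\sqrt e/2}\Big)^T\leqslant(10\kappa)^T\exp\Big(-\frac{T^2}{4\kappa}\Big).
\]
Taking the product over $j$ gives the result.
\end{proof}

\section{Polylogarithms and linear forms}\label{S3}

From here to the end of \S\ref{S6}, we fix positive integers $m$ and $D$.

\begin{definition}[polynomials]
Give the indeterminate $S$ weight $1$, and give each of $Y_1,\dots,Y_m$ weight $k-1$. Let $\cH\subset\Q[S,Y_1,\dots,Y_m]$ be spanned by the monomials of weight at most $(k-1)D$. Put
\[
N:=\dim_\Q\cH,\qquad\cH[z]:=\cH\otimes\Q[z],\qquad\cH(z):=\cH\otimes\Q(z).
\]
Let $\nabla$ be the derivation of $\Q(z)[S,Y_1,\dots,Y_m]$ that extends $\de/\de z$ and satisfies
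\[
\nabla S=\frac1z,\qquad\nabla Y_b=\frac{b^kz^{b-1}}{1-z^b}\cdot\frac{(-S)^{k-1}}{(k-1)!}\quad(1\leqslant b\leqslant m).
\]
\end{definition}

The derivation $\nabla$ does not increase weights, so it preserves $\cH(z)$. Counting the monomials without $S$ gives
\begin{equation}\label{N}
N\geqslant\binom{m+D}D.
\end{equation}
We identify $\Q$-linear maps $\cH\to\C$ with vectors in $\C^N$, through their values on the monomials.

\begin{definition}[linear forms]
Let $\omega$ be a root of unity of order $q>m$. For $z$ near $\omega$, let $\tau_\omega$ be the substitution
\[
S\mapsto S+\log\frac z\omega,\qquad
Y_b\mapsto Y_b+\int_\omega^z\frac{b^kx^{b-1}}{1-x^b}\cdot\frac{(-S-\log(x/\omega))^{k-1}}{(k-1)!}\,\de x.
\]
It does not increase weights. For $P\in\cH(z)$ and $\lambda\in\C^N$, we can therefore define a meromorphic germ at $\omega$ by
\[
\langle P,\lambda\rangle_\omega:=\lambda(\tau_\omega P).
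\]
\end{definition}

This pairing is $\Q(z)$-linear in $P$ and $\C$-linear in $\lambda$. The identity $(\de/\de z)\circ\tau_\omega=\tau_\omega\circ\nabla$ holds on $z$, $S$ and each $Y_b$. Hence
\begin{equation}\label{horizontal}
\frac{\de}{\de z}\langle P,\lambda\rangle_\omega=\langle\nabla P,\lambda\rangle_\omega.
\end{equation}
Note also that $\tau_\omega$ is the identity at $z=\omega$.

Every root of unity of order at most $m$ is at distance at least $4/(mq)$ from $\omega$. So for $P\in\cH[z]$ the germ $\langle P,\lambda\rangle_\omega$ is holomorphic on the disc $|z-\omega|\leqslant q^{-2}$. We expand it in the local parameter $w$ given by
\begin{equation}\label{w}
z=\omega(1+qw).
\end{equation}

\begin{lemma}\label{arith}
Let $P\in\cH[z]$ have integer coefficients, let $\Lambda\in\Z[z]^N$, and let $0\leqslant p<n$. Put $\Delta_n:=(k-1)!^DL_n^{kD}$. For $\omega$ of order $q>m$, the number
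\[
a(\omega):=\Delta_n\cdot[w^p]\langle P,\Lambda(\omega)\rangle_\omega
\]
lies in $\Z[\omega]$. Moreover, $\gamma(a(\omega))=a(\gamma(\omega))$ for every $\gamma\in\operatorname{Gal}(K_q/\Q)$.
\end{lemma}

\begin{proof}
We have $\log(z/\omega)=\log(1+qw)$, so $L_n\tau_\omega S$ has integer coefficients modulo $w^n$. For $1\leqslant b\leqslant m$, the number $\omega^b$ is a $q$-th root of unity other than $1$. Thus $1-\omega^b$ divides $q$ in $\Z[\omega]$, and
\[
1-\omega^b(1+qw)^b\in(1-\omega^b)\big(1+w\Z[\omega][w]\big).
\]
It follows that
\[
\frac{z^{b-1}\,\de z}{1-z^b}=\frac{q\,\omega^b(1+qw)^{b-1}}{1-\omega^b(1+qw)^b}\,\de w\in\Z[\omega][[w]]\,\de w.
\]
Modulo $w^n$, integration costs one more factor $L_n$. So $(k-1)!L_n^k\tau_\omega Y_b$ has coefficients in $\Z[\omega]$ modulo $w^n$. A monomial $S^jY^\alpha$ of $\cH$ satisfies $|\alpha|\leqslant D$ and $j+k|\alpha|\leqslant kD$, which proves the first claim. The second holds because all these Taylor coefficients are obtained by evaluating at $\omega$ elements of $\Q(z)$ that depend on $\omega$ only through $q$.
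\end{proof}

We now single out one linear map. Define $\lambda_\omega\in\C^N$ by
\[
\lambda_\omega(P):=P\big(0,\Li_k(\omega),\Li_k(\omega^2),\dots,\Li_k(\omega^m)\big)\qquad(P\in\cH).
\]
Then $\langle P,\lambda_\omega\rangle_\omega$ is obtained from $P$ by substituting $y_0:=\log(z/\omega)$ for $S$ and
\begin{equation}\label{yb}
y_b:=\Li_k(\omega^b)+\int_\omega^z\frac{b^kx^{b-1}}{1-x^b}\cdot\frac{(-\log(x/\omega))^{k-1}}{(k-1)!}\,\de x
\end{equation}
for $Y_b$.

\begin{lemma}\label{nonzero}
If $P\in\cH(z)$ is nonzero, then the germ $\langle P,\lambda_\omega\rangle_\omega$ is nonzero.
\end{lemma}

\begin{proof}
We show that $y_0,\dots,y_m$ are algebraically independent over $\C(z)$. The function $y_0$ is transcendental. Suppose that, for some $b\geqslant1$, the function $y_b$ is a root of a nonzero polynomial with coefficients in $\C[z,y_0,\dots,y_{b-1}]$. Continue this relation analytically to a point near a primitive $b$-th root of unity $\xi$.

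The continuations of $y_0,\dots,y_{b-1}$ are holomorphic at $\xi$. We have $y_0(\xi)\neq0$, because $\exp y_0(\xi)=\xi/\omega\neq1$. Hence $y_b'$ has a simple pole at $\xi$. A small loop around $\xi$ thus fixes the polynomial and adds a nonzero constant to $y_b$. Repeating the loop produces infinitely many roots, a contradiction.
\end{proof}

Call a closed disc in the $t$-plane \emph{admissible} if its centre is purely imaginary and $e^{bt}\neq1$ on the disc for all $1\leqslant b\leqslant m$. On such a disc, the germs attached to different $\omega$ come from a few common functions.

\begin{lemma}\label{common}
Let $\cD$ be an admissible disc and let $P\in\cH[z]$. There are functions $f_0,\dots,f_{kD-1}$, holomorphic near $\cD$, with the following property. If $t_\omega\in\cD$ and $\omega=e^{t_\omega}$ is a root of unity, then for $t$ near $t_\omega$,
\[
\langle P,\lambda_\omega\rangle_\omega(e^t)=\sum_{c=0}^{kD-1}t_\omega^c\,f_c(t).
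\]
\end{lemma}

\begin{proof}
The function $\Li_0(e^{bt})=e^{bt}/(1-e^{bt})$ is holomorphic near $\cD$. For $\operatorname{Re}t<0$ we have $\frac{\de}{\de t}\Li_j(e^{bt})=b\Li_{j-1}(e^{bt})$. So each $\Li_j(e^{bt})$ extends from the left half of $\cD$ to a neighbourhood of $\cD$. By continuity, the extension of $\Li_k(e^{bt})$ takes the value $\Li_k(\omega^b)$ at $t_\omega$. We claim that
\[
y_0(e^t)=t-t_\omega,\qquad y_b(e^t)=\sum_{j=0}^{k-1}\frac{b^j(t_\omega-t)^j}{j!}\Li_{k-j}(e^{bt}).
\]
The first identity is clear. In the second, both sides agree at $t_\omega$. The derivative of the sum telescopes to $b^k(t_\omega-t)^{k-1}\Li_0(e^{bt})/(k-1)!$, which agrees with \eqref{yb}.

Thus a monomial of $\cH$ becomes a polynomial in $t_\omega$ of degree at most $(k-1)D<kD$. Its coefficients are holomorphic near $\cD$ and do not depend on $\omega$.
\end{proof}

\section{From Hurwitz zeta values to polylogarithms}\label{S4}

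Lemma \ref{arith} applies to the vectors $\Lambda(\omega)$, and Lemma \ref{common} to the vectors $\lambda_\omega$. Relations between Hurwitz zeta values let us express the latter through few of the former.

\begin{definition}
Let $\Omega$ be a set of roots of unity and let $q>m$. A finite set $\cF\subset\Z[z]^N$ \emph{covers $\Omega$ at $q$} if
\[
\lambda_\omega\in\Span_\C\{\Lambda(\omega):\Lambda\in\cF\}\qquad\text{for every $\omega\in\Omega$ of order $q$.}
\]
\end{definition}

Let $V_k^{(D)}(q)$ be the $\Q$-span of $1$ and of all products of at most $D$ elements of $V_k(q)$.

\begin{lemma}\label{cover}
Let $q\geqslant3$ and $q>m$. Suppose that $V_k^{(D)}(q)$ has type $(d,d')$ at $q$, and that $\Omega$ has $A$ elements of order $q$. Then some set with at most $d+d'A$ elements covers $\Omega$ at $q$.
\end{lemma}

\begin{proof}
Let $V_k^{(D)}(q)\subset W+W'$ as in the definition of type. Take a $\Q$-basis $(x_\nu)$ of $W$ and a $K_q$-basis $(x_j')$ of $W'$.

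For $\omega$ of order $q$, Lemma \ref{fourier} shows that each coordinate of $\lambda_\omega$ is either $0$ or $\prod_bF_q(\omega^b)^{\alpha_b}$ with $|\alpha|\leqslant D$. So it is the value at $\omega$ of a polynomial with coefficients in $V_k^{(D)}(q)$, and this polynomial does not depend on $\omega$. Express its coefficients in terms of the $x_\nu$ and $x_j'$. We obtain
\[
\lambda_\omega=\sum_\nu x_\nu\Lambda_\nu(\omega)+\sum_jx_j'\,\mathbf v_{j,\omega},
\]
where $\Lambda_\nu\in\Q[z]^N$ is independent of $\omega$, and $\mathbf v_{j,\omega}\in K_q^N$.

Since $K_q=\Q[\omega]$, for each $j$ and each $\omega\in\Omega$ of order $q$ there is $\Lambda_{j,\omega}\in\Q[z]^N$ with $\Lambda_{j,\omega}(\omega)=\mathbf v_{j,\omega}$. After clearing denominators, the $\Lambda_\nu$ and the $\Lambda_{j,\omega}$ form the required set.
\end{proof}

\section{A zero estimate}\label{S5}

Let $\cQ$ be a finite set of integers larger than $m$, and let $Z$ be the set of roots of unity whose order lies in $\cQ$. For each $q\in\cQ$, fix a finite set $\cF_q\subset\Z[z]^N$. For $\omega\in Z$ of order $q$, put
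\[
U_\omega:=\Span_\C\{\Lambda(\omega):\Lambda\in\cF_q\}.
\]

\begin{definition}
A \emph{submodule} is a nonzero $\Q(z)$-subspace $\cM\subset\cH(z)$ with $\nabla\cM\subset\cM$. For $\omega\in Z$, put
\[
\cM_\omega^\perp:=\{\lambda\in\C^N:\langle P,\lambda\rangle_\omega=0\text{ for all }P\in\cM\},\qquad
\rk_\omega\cM:=\dim_\C\frac{U_\omega}{U_\omega\cap\cM_\omega^\perp}.
\]
The \emph{slope} of $\cM$ is $\big(\sum_{\omega\in Z}\rk_\omega\cM\big)/\dim_{\Q(z)}\cM$. Only finitely many slopes are possible, and we let $\sigma$ be the least one.
\end{definition}

\begin{lemma}\label{zero}
There is a constant $C_0$, independent of $n$, with the following property. Let $n\geqslant N$, and let $P\in\cH[z]$ be nonzero. If $\langle P,\lambda\rangle_\omega$ vanishes to order at least $n$ at $\omega$ for all $\omega\in Z$ and $\lambda\in U_\omega$, then
\[
\deg_zP\geqslant\sigma n-C_0.
\]
\end{lemma}

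\begin{proof}
Let $\cN$ be the submodule generated by $P$, and let $\rho$ be its dimension. Put $R(z):=z\prod_{b=1}^m(1-z^b)$ and $P_j:=(R\nabla)^jP$. Then $P_0,\dots,P_{\rho-1}$ form a basis of $\cN$. They lie in $\cH[z]$ and have degree at most $\deg_zP+N\deg R$. Let $\Pi(z)$ be the $\rho\times N$ matrix of their coordinates in the monomial basis. It has a nonzero minor of order $\rho$, which is a polynomial of degree at most $\rho(\deg_zP+N\deg R)$.

Fix $\omega\in Z$ and write $r=\rk_\omega\cN$. By \eqref{horizontal}, the kernel of $\lambda\mapsto\langle P,\lambda\rangle_\omega$ is $\cN_\omega^\perp$. Also by \eqref{horizontal}, its image consists of solutions of one linear differential equation of order $\rho$. So $\cN_\omega^\perp$ has codimension at most $\rho$. We may therefore choose a basis $\lambda_1,\dots,\lambda_N$ of $\C^N$ with
\[
\lambda_1,\dots,\lambda_r\in U_\omega,\qquad\lambda_{\rho+1},\dots,\lambda_N\in\cN_\omega^\perp.
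\]
Consider the $\rho\times N$ matrix with entries
\[
\langle P_j,\lambda_l\rangle_\omega=\Big(R\frac{\de}{\de z}\Big)^j\langle P,\lambda_l\rangle_\omega.
\]
Its last $N-\rho$ columns are zero, and its first $r$ columns vanish to order at least $n-N$ at $\omega$. So all its minors of order $\rho$ vanish to order at least $r(n-N)$.

This matrix equals $\Pi(z)\Theta(z)$, where $\Theta$ is the $N\times N$ matrix of pairings of the monomials with the $\lambda_l$. The matrix $\Theta$ is holomorphic and invertible at $\omega$, because $\tau_\omega$ is the identity there. By the Cauchy--Binet formula, the minors of order $\rho$ of $\Pi$ also vanish to order at least $r(n-N)$ at $\omega$.

Counting the zeros of a nonzero minor, we find
\[
\rho\sigma(n-N)\leqslant(n-N)\sum_{\omega\in Z}\rk_\omega\cN\leqslant\rho(\deg_zP+N\deg R).
\]
The lemma follows with $C_0=N(\sigma+\deg R)$.
\end{proof}

\section{Estimates of a determinant}\label{S6}

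We keep the notation of \S\ref{S5}, and write $\Phi:=|Z|=\sum_{q\in\cQ}\varphi(q)$.

\begin{proposition}\label{key}
Let $Q\geqslant3$ and suppose that $\cQ\subset(m,Q]$. For $1\leqslant j\leqslant J$, let $\cD_j$ be an admissible disc with centre $t_j$ and radius $r_j\geqslant Q^{-2}$. Let $\Omega_1,\dots,\Omega_J$ be disjoint nonempty subsets of $Z$ such that each $\omega\in\Omega_j$ equals $e^{t_\omega}$ for some $t_\omega$ with $|t_\omega-t_j|\leqslant r_j/4$.

Suppose that each $\cF_q$ has at most $g$ elements and covers $\Omega:=\bigcup_j\Omega_j$ at $q$. If
\begin{equation}\label{dense}
|\Omega_j|\geqslant8kD\,r_j\,\frac{g\Phi}N\qquad(1\leqslant j\leqslant J),
\end{equation}
then
\[
\sum_{j=1}^J|\Omega_j|^2\leqslant8kD\,(kD+6\log Q)\,g\Phi.
\]
\end{proposition}

The proof occupies the rest of this section. We let an integer $n$ tend to infinity while all the data of the proposition stay fixed. Implied constants may depend on these data, but not on $n$. In particular, the sizes of the coefficients in $\cF_q$ will play no role.

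\subsection{The matrix}

Choose a submodule $\cM$ of slope $\sigma$. Let $\rho$ be its dimension, and let $E_1,\dots,E_\rho\in\cH[z]$ be a basis with integer coefficients. Since $\dim U_\omega\leqslant\min(g,N)$, and $\sigma$ is at most the slope of $\cH(z)$, we have
\begin{equation}\label{slope}
\sigma\leqslant\frac{g\Phi}N,\qquad\sigma\leqslant\Phi\leqslant Q^2,\qquad\rho\sigma=\sum_{\omega\in Z}\rk_\omega\cM\leqslant g\Phi.
\end{equation}
By the covering hypothesis and Lemma \ref{nonzero},
\begin{equation}\label{survive}
\lambda_\omega\in U_\omega\setminus\cM_\omega^\perp\qquad(\omega\in\Omega).
\end{equation}
In particular, $\sigma>0$.

For each $q\in\cQ$, choose $\cF_q'\subset\cF_q$ such that the vectors $\Lambda(\omega)$, $\Lambda\in\cF_q'$, give a basis of $U_\omega/(U_\omega\cap\cM_\omega^\perp)$. One choice works for all $\omega$ of order $q$. Indeed, linear dependence of vectors $\Lambda(\omega)$ modulo $\cM_\omega^\perp$ means linear dependence of the families $\big([w^p]\langle E_\nu,\Lambda(\omega)\rangle_\omega\big)_{\nu,p}$. By Lemma \ref{arith}, these families have entries in $K_q$, and changing $\omega$ conjugates them.

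Put $h:=\lfloor\sigma n\rfloor-C_1$, where $C_1$ is a fixed integer larger than $C_0+\max_\nu\deg_zE_\nu$. Let $B_n$ be the matrix with entries
\[
[w^p]\langle z^uE_\nu,\Lambda(\omega)\rangle_\omega.
\]
Its rows are indexed by $(\omega,\Lambda,p)$, where $\omega\in Z$, $\Lambda\in\cF_q'$ for the order $q$ of $\omega$, and $0\leqslant p<n$. Its columns are indexed by $(u,\nu)$, where $0\leqslant u<h$ and $1\leqslant\nu\leqslant\rho$. So it has $\rho\sigma n$ rows and $\rho h=\rho\sigma n-O(1)$ columns. We shall estimate $\det(B_n^*B_n)$, where $B_n^*$ is the conjugate transpose.

\subsection{The lower bound}

\begin{lemma}\label{lower}
As $n\to+\infty$, we have $\det(B_n^*B_n)^{1/2}\geqslant\exp\big(-kDg\Phi n^2+o(n^2)\big)$.
\end{lemma}

\begin{proof}
By Lemma \ref{arith}, the entries of $\Delta_nB_n$ are algebraic integers in the cyclotomic field $\Q(Z)$, and the Galois group of this field permutes the rows. This group is abelian, so its elements commute with complex conjugation. Hence $\Delta_n^2B_n^*B_n$ has entries in $\Z$.

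If this matrix were singular, it would annihilate a nonzero rational vector $x=(x_{u,\nu})$, and then $B_nx=0$. The element $P=\sum x_{u,\nu}z^uE_\nu$ of $\cM$ would be nonzero, of degree less than $\sigma n-C_0$. By the choice of $\cF_q'$, the germ $\langle P,\lambda\rangle_\omega$ would vanish to order at least $n$ for all $\omega\in Z$ and $\lambda\in U_\omega$. This contradicts Lemma \ref{zero}.

Therefore $\det(B_n^*B_n)\geqslant\Delta_n^{-2\rho h}$. Finally, $\rho h\leqslant g\Phi n$ by \eqref{slope}, and $\log\Delta_n=kDn+o(n)$ by the prime number theorem.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{upper}
As $n\to+\infty$, we have
\[
\det(B_n^*B_n)^{1/2}\leqslant\exp\Big(\Big(6g\Phi\log Q-\frac1{8kD}\sum_{j=1}^J|\Omega_j|^2\Big)n^2+o(n^2)\Big).
\]
\end{lemma}

\begin{proof}
Let $\omega\in\Omega$. By \eqref{survive}, we can exchange one of the vectors $\Lambda(\omega)$, $\Lambda\in\cF_q'$, for $\lambda_\omega$ and still have a basis of $U_\omega/(U_\omega\cap\cM_\omega^\perp)$. Do this for every $\omega\in\Omega$, and let $\widetilde B_n$ be the resulting matrix.

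Then $B_n$ is the product of a block diagonal matrix and $\widetilde B_n$. There is one block for each pair $(\omega,p)$, and it depends only on $\omega$. Hence $\|B_nx\|\leqslant C\|\widetilde B_nx\|$ for all $x$, with $C$ independent of $n$. It follows that
\[
\det(B_n^*B_n)\leqslant e^{O(n)}\det(\widetilde B_n^*\widetilde B_n).
\]
By the Cauchy--Binet formula, the last determinant is the sum of the squared moduli of the maximal minors of $\widetilde B_n$. There are $n^{O(1)}$ such minors, and each omits $O(1)$ rows. We bound them with Lemma \ref{det}.

Let $\omega\in Z$, and let $f$ be holomorphic on the disc $|z-\omega|\leqslant1/(8Q^2)$. By \eqref{w} and Cauchy's inequality,
\begin{equation}\label{cauchy}
\big|[w^p]f\big|\leqslant(8Q^3)^n\sup|f|\qquad(0\leqslant p<n).
\end{equation}
On this disc we have $|z^u|\leqslant e^{n/8}$, because $u<h\leqslant Q^2n$. Since $8e^{1/8}\leqslant Q^3$, all entries of $\widetilde B_n$ are $O(Q^{6n})$.

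Now fix $j$, and consider the $|\Omega_j|n$ rows that come from the vectors $\lambda_\omega$ with $\omega\in\Omega_j$. Apply Lemma \ref{common} to $\cD_j$ and to each $E_\nu$, obtaining functions $f_{\nu,c}$ independent of $n$ and $\omega$. Expand
\[
e^{ut}f_{\nu,c}(t)=\sum_{l=0}^{+\infty}a_{j,c,l}(u,\nu)\Big(\frac{t-t_j}{r_j}\Big)^l.
\]
As $t_j$ is purely imaginary, $|e^{ut}|\leqslant e^{\sigma r_jn}$ on $\cD_j$. So $a_{j,c,l}(u,\nu)=O(e^{\sigma r_jn})$ uniformly. Let $\mathbf a_{j,c,l}$ be the row vector with these entries. The row attached to $\lambda_\omega$ and $p$ equals $\sum_{c,l}\gamma_{c,l}\mathbf a_{j,c,l}$, where
\[
\gamma_{c,l}=t_\omega^c\cdot[w^p]\Big(\frac{t_\omega+\log(z/\omega)-t_j}{r_j}\Big)^l.
\]
For $|z-\omega|\leqslant1/(8Q^2)$ we have $|\log(z/\omega)|\leqslant1/(4Q^2)\leqslant r_j/4$. So the fraction in parentheses has modulus at most $1/2$, and \eqref{cauchy} gives $\gamma_{c,l}=O(2^{-l}Q^{6n})$.

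Lemma \ref{det} therefore applies to each maximal minor, with
\[
\kappa=kD,\quad M=\rho h\leqslant g\Phi n,\quad H=C'Q^{6n},\quad G_j=C'e^{\sigma r_jn},\quad T_j=|\Omega_j|n-O(1),
\]
where $C'\geqslant1$ is a constant. The modulus of the minor is at most
\[
\exp\Big(6g\Phi n^2\log Q+\sum_{j=1}^J\Big(\sigma r_j|\Omega_j|-\frac{|\Omega_j|^2}{4kD}\Big)n^2+O(n\log n)\Big).
\]
By \eqref{slope} and \eqref{dense}, we have $\sigma r_j\leqslant|\Omega_j|/(8kD)$. The lemma follows.
\end{proof}

Comparing the coefficients of $n^2$ in Lemmas \ref{lower} and \ref{upper} proves Proposition \ref{key}.

\section{Choice of the arcs}\label{S7}

An admissible disc must fit into a gap between roots of unity of order at most $m$. The widest gaps lie next to the roots of unity of small order, and we place our discs there.

\begin{proposition}\label{count}
Let $X$ be larger than a suitable absolute constant. Let $m,D,v_0$ be positive integers with $v_0\leqslant m$ and $v_0m\leqslant X^{9/10}$. Let $\cQ$ be a set of integers $q\in(X,2X]$ such that $V_k^{(D)}(q)$ has type $(d,d')$ at $q$. Put $g:=d+d'v_0X/m$. If
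\begin{equation}\label{enough}
\binom{m+D}D\geqslant256kDg,
\end{equation}
then
\[
\sum_{q\in\cQ}\varphi(q)\ll_k\frac{m^2gD(D+\log X)}{\log(2v_0)}.
\]
\end{proposition}

\begin{proof}
We may assume that $\cQ$ is nonempty. Define $Z$ and $\Phi$ as before, and put $Q=2X$.

Consider the reduced fractions $u/v\in[0,1)$ with $v\leqslant v_0$. The open interval
\[
\Big(\frac uv,\ \frac uv+\frac1{vm}\Big)
\]
contains no fraction with denominator at most $m$. Since $v_0\leqslant m$, these intervals are pairwise disjoint and lie in $(0,1)$. Let $\theta_{u/v}$ be the midpoint of the interval. The disc with centre $2\pi i\theta_{u/v}$ and radius $r_{u/v}:=\pi/(2vm)$ is admissible, and $r_{u/v}\geqslant Q^{-2}$. Put
\[
\Omega_{u/v}:=Z\cap\Big\{e^{2\pi i\theta}:\ \theta\in\mathbb R,\ |\theta-\theta_{u/v}|\leqslant\frac1{16vm}\Big\}.
\]
These sets are disjoint, and their points satisfy $|2\pi i\theta-2\pi i\theta_{u/v}|\leqslant r_{u/v}/4$.

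By Lemma \ref{fractions}, for each $q\in\cQ$ the number of elements of order $q$ in $\Omega_{u/v}$ lies between $\varphi(q)/(16vm)$ and $\varphi(q)/(4vm)$. So the union $\Omega$ of these sets has at most
\[
\sum_{v\leqslant v_0}\varphi(v)\frac{\varphi(q)}{4vm}\leqslant\frac{v_0X}m
\]
elements of order $q$. By Lemma \ref{cover}, some set $\cF_q$ with at most $g$ elements covers $\Omega$ at $q$. Moreover, \eqref{N} and \eqref{enough} give $N\geqslant64\pi kDg$. Hence
\[
|\Omega_{u/v}|\geqslant\frac{\Phi}{16vm}\geqslant8kD\,r_{u/v}\,\frac{g\Phi}N.
\]
All hypotheses of Proposition \ref{key} hold, and it yields
\[
\frac{\Phi^2}{256m^2}\sum_{v\leqslant v_0}\frac{\varphi(v)}{v^2}\leqslant8kD\big(kD+6\log(2X)\big)g\Phi.
\]
Since $\sum_{v\leqslant v_0}\varphi(v)/v^2\gg\log(2v_0)$, the proposition follows.
\end{proof}

\section{Proofs of the main theorems}\label{S8}

\begin{proof}[\textbf{Proof of Theorem \ref{quant}}]
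We may assume that $X$ is large in terms of $k$. For $q\in\cQ$, the space $V_k^{(1)}(q)=\Q+V_k(q)$ has type $(d+1,d')$ at $q$. Given a positive integer $v_0$, take
\[
D=1,\qquad m=\Big\lceil512k\big(d+\sqrt{d'v_0X}\big)\Big\rceil.
\]
Then
\[
g=d+1+\frac{d'v_0X}m\leqslant2\big(d+\sqrt{d'v_0X}\big)\leqslant\frac m{256k},
\]
so \eqref{enough} holds. Provided that $v_0\leqslant m$ and $v_0m\leqslant X^{9/10}$, Proposition \ref{count} gives
\begin{equation}\label{cubic}
\sum_{q\in\cQ}\varphi(q)\ll_k\big(d+\sqrt{d'v_0X}\big)^3\frac{\log X}{\log(2v_0)}.
\end{equation}

The left side is trivially $O(X^2)$. To prove \eqref{quant1}, we may thus assume that $d+\sqrt{d'X}\leqslant X^{2/3}$. Then \eqref{cubic} applies with $v_0=1$.

To prove \eqref{quant2}, we may assume that $d\leqslant X^{2/3}$ and $\varepsilon\leqslant1/10$. Take $v_0=\lfloor X^\varepsilon\rfloor$. Then $\sqrt{d'v_0X}\leqslant d$ and $X^{1/2}\leqslant m\ll_kX^{2/3}$, so \eqref{cubic} applies. It gives \eqref{quant2}, because $\log(2v_0)\geqslant\varepsilon\log X$.
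\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We have $\sum_{X<q\leqslant2X}1/\varphi(q)\ll1$. So by the Cauchy--Schwarz inequality, every set $\cQ$ of integers in $(X,2X]$ satisfies
\begin{equation}\label{CS}
|\cQ|^2\ll\sum_{q\in\cQ}\varphi(q).
\end{equation}
Fix $\eta>0$, and let $X$ be large in terms of $\eta$ and $\psi$. Then $\psi(q)\leqslant\eta$ for $q>X$. In each part, let $\cQ$ be the set of exceptions in $(X,2X]$. Implied constants depend only on $k$.

(1) By \eqref{even}, Theorem \ref{quant} applies with $d=\eta(2X)^{2/3}$ and $d'=1$. We have $d^2\geqslant X^{11/10}$. So \eqref{quant2} and \eqref{CS} give $|\cQ|\ll\eta^{3/2}X$.

(2) Take $d=\eta(2X)^{2/3}(\log X)^{-1/3}$ and $d'=1$. Again $d^2\geqslant X^{11/10}$, and \eqref{quant2} gives $\sum_{p\in\cQ}(p-1)\ll\eta^3X^2/\log X$. Thus $|\cQ|\ll\eta^3X/\log X$.

(3) Take $d=1$ and $d'=\eta(2X)^{1/3}(\log X)^{-2/3}$. Then \eqref{quant1} and \eqref{CS} give $|\cQ|\ll\eta^{3/4}X$.

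In each case, sum over dyadic intervals and then let $\eta\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thin}}]
Let $X<q\leqslant2X$, and suppose that $\delta_k(q)\leqslant y$. Then $V_k(q)$ lies in the $F$-span of at most $y$ numbers, for some field $F$ of degree at most $2X$. For any $D\geqslant1$, the space $V_k^{(D)}(q)$ lies in the $F$-span of the monomials of degree at most $D$ in these numbers. So it has type $(g,0)$ at $q$, where
\[
g=2X(y+1)^D.
\]
We apply Proposition \ref{count} with $v_0=1$, and use $\varphi(q)\gg X/\log X$.

For the first estimate, take $y=(2X)^{1/D^2}$ and $m=\lceil X^{2/D}\rceil$. Then $g\ll_DX^{1+1/D}$ and $\binom{m+D}D\geqslant X^2/D!$. Since $D\geqslant3$, the hypotheses of the proposition hold for large $X$. The number of exceptions in $(X,2X]$ is therefore
\[
\ll_{k,D}X^{4/D}\cdot X^{1+1/D}\cdot\log X\cdot\frac{\log X}X\ll_DX^{6/D}.
\]

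For the second estimate, take $y=s$, and now let $m=D=\lceil3\log X\rceil$. Here we count the monomials exactly, so that we may take $g=2X\binom{s+D}D\ll_sX(\log X)^s$. As $\binom{2D}D\geqslant2^D\geqslant X^2$, the hypotheses hold for large $X$. The number of exceptions in $(X,2X]$ is
\[
\ll_{k,s}X(\log X)^{s+4}\cdot\frac{\log X}X=(\log X)^{s+5}.
\]

Summing over dyadic intervals proves both estimates. Finally, $\ex_k(q)=0$ implies $\delta_k(q)\leqslant1$, which gives the last assertion.
\end{proof}

\end{document}
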